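\documentclass[a4paper]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\normalfont{(\roman*)}}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fT}{\mathfrak T}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\pa}[1]{\langle #1\rangle}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\GL}{GL}
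\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tp}{type}
\newcommand{\bSht}{\overline{\Sht}{}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Normal Crossings Compactifications of Moduli of Shtukas for All Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the truncated stacks of shtukas for an arbitrary connected reductive group over a global function field and an arbitrary parahoric model. The group may be non-split and wildly ramified, the modifications are arbitrary, and the legs may meet each other and the bad places. Locally the compactification is the product of the usual local model with an affine space, and the boundary is a union of coordinate hyperplanes. In particular, we obtain smooth compactifications of the stacks of unitary shtukas and of minuscule $\mathcal D$-shtukas. As an application, the cohomology sheaves of every sufficiently deep truncation are lisse, at any level.
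\end{abstract}
\maketitle

\section*{Introduction}
\subsection*{Motivation}
Let $X$ be a smooth projective geometrically connected curve over $\Fq$ with function field $F$, and let $G$ be a connected reductive group over $F$. The stacks of $G$-shtukas take the place of Shimura varieties over $F$. For $\GL_r$ with one simple zero and one simple pole, their Harder--Narasimhan truncations were given smooth compactifications by Drinfeld \cite{Dr} for $r=2$ and by L.~Lafforgue \cite{La} in general. This was a main step towards the Langlands correspondence for $\GL_r$. Ngo Dac \cite{ND} recovered these compactifications by GIT and allowed more general modifications. With the case of other groups in mind, Beck \cite{Be} constructed moduli spaces of complex principal bundles decorated by a point of the wonderful compactification.

The closest result to ours is due to Ngo Dac and Varshavsky \cite{NV}. They compactify the stacks of shtukas with arbitrary modifications for $\GL_r$, and for division algebras with legs away from the ramification. Their main theorems assert properness and do not describe the singularities at the boundary. They leave general $G$ to a later paper. (An unpublished manuscript of theirs on general $G$, which we have not seen, is mentioned in \cite[\S6.1]{Yun}.)

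We construct a compactification for every $G$ and every parahoric model, over all positions of the legs, and determine its local structure. The main result, Theorem \ref{main}, says that it is proper, that it has no singularities other than those of the Schubert varieties bounding the modifications, and that its boundary has normal crossings relative to the legs. As in \cite{La}, it is an Artin stack with finite, possibly non-reduced, stabilizers. The problem is non-trivial even for anisotropic groups, whose stacks of shtukas need not be proper \cite{Lau,CKP}.

For a level structure of any depth away from the legs we obtain a compactification whose boundary singularities do not vary with the legs (Theorem \ref{level}). We do not resolve these singularities, and we do not prove that the coarse spaces are projective.

\subsection*{Outline}
Section \ref{s1} collects facts about reductions of torsors. In Section \ref{s2} we let an isomorphism of torsors degenerate to a $\Gm$-equivariant torsor on the product of $X$ with a chain of rational curves. Such chains were used by Martens and Thaddeus \cite{MT} to compactify reductive groups, following Kausz, and the chain with one node is the test object for separatedness in \cite{He17,AHH}. Our chains acquire extra components where a complete homomorphism would have a base point on $X$.

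In Section \ref{s3} we impose a stability condition of the shape used for decorated bundles in \cite{Be,ND}. The central point is an estimate which derives the vanishing of an obstruction group from stability. The transversality of Frobenius, used as in \cite{La,Va}, then gives the local structure. The stable limit of a family is found as the minimum of a convex function on a building, in the spirit of the non-archimedean Kempf--Ness theory of \cite{Bu}. Section \ref{s4} treats level structures and examples.

\subsection*{Notation and Conventions}
The letter $k$ denotes an algebraically closed field over $\Fb$. For an $\Fq$-scheme $S$ we put $\tau:=\mathrm{id}_X\times\mathrm{Frob}_S$. If $E$ is a torsor and $V$ a representation, $V(E)$ is the associated bundle. Constants implied by $O(\cdot)$ depend only on the curve, the group scheme, the bound on the modifications and the auxiliary data fixed in Section \ref{s1}. They never depend on the stability parameter $\mu$.

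\section{Preliminaries}\label{s1}
\subsection{Parahoric Group Schemes}
Let $\GG$ be a smooth affine group scheme over $X$ with connected fibers and generic fiber $G$, which is parahoric at every closed point. The stack $\Bun$ of $\GG$-torsors is algebraic and locally of finite type, with affine diagonal. We fix a closed embedding $\GG\subset\GL(V)$ with quasi-affine quotient, where $V$ is a vector bundle on $X$. The morphism $E\mapsto V(E)$ is of finite type. The Beilinson--Drinfeld Grassmannians of $\GG$, and of its twists by torsors, are ind-projective. For these facts see \cite{He10,AH,Ri}.

Over $k(X)$ the group $G$ is quasi-split, and torsors under connected reductive groups are trivial (Steinberg, Borel--Springer). Over $\Fb(X)$ we fix a maximal split torus $A$ and a Borel subgroup containing it, with unipotent radical $U$. The torus $A$ stays maximal split over $k(X)$. Let $\Delta$ index the simple relative roots, and let $\fa\subset X_*(A)_\QQ$ be the span of the coroots, with dominant chamber $\fa^+$ and the norm given by the Killing form. Frobenius acts on $\Delta$ and on dominant cocharacters by an automorphism $\sigma$ of finite order.

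Let $\om_i\in X_*(A)\cap\fa$ be a fixed common multiple of the fundamental coweights. For $J\subset\Delta$ let $L_J$ be the centralizer of the $\om_i$, $i\in J$. A cocharacter $\la$ defines parabolic subgroups $P_\la=L_\la U_\la$ and $P^-_\la$, of non-negative and non-positive weights respectively. Let $\chi_i$ be the weight of the line $\det\Lie U_{\om_i}$ in $\bigwedge\Lie G$, and let $V_i$ be the subrepresentation generated by this line. By saturation $V_i$ extends to a representation of $\GG$ over $X_{\Fb}$. The weight $\chi_i$ is a positive multiple of the $i$-th fundamental weight, and all weights of $V_i$ lie in the convex hull of its Weyl orbit.

\begin{lemma}
There are a finite Galois cover $X'\to X$, a reductive group scheme $\GG'$ over $X'$ with a compatible Galois action, and an equivariant homomorphism $\GG_{X'}\to\GG'$ which is generically an isomorphism.
\end{lemma}
\begin{proof}
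At each of the finitely many places where $\GG$ is not reductive, choose a rational point of the building which defines $\GG$. It becomes hyperspecial over every sufficiently large finite Galois extension of the local field (cf.\ \cite[Lemma 2.4]{Lar}). Choose a Galois extension of $F$ which splits $G$ and has such completions, and glue in the hyperspecial models. The homomorphism exists by \cite[II, 1.7.6]{BT}.
\end{proof}

We always work on one connected component of $X'_k$, again denoted by $X'_k$, and write $\Gamma$ for its Galois group over $X_k$. Nothing depends on this choice. A $\GG$-torsor $E$ on $X_k$ has an adjoint bundle $\ad E$. Its pullback to $X'_k$ is a subsheaf of fixed colength in the adjoint bundle $\fg(E)$ of the induced $\GG'$-torsor. Likewise, $V_{X'}$ has finite colength in a representation $V'$ of $\GG'$. We denote by $\partial(E)$ the collection of degrees of the line bundles attached to the characters of $\GG'$. It is locally constant in families.

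\subsection{Weighted Reductions}
\begin{definition}
A \emph{weighted reduction} $\xi$ of a torsor $E$ on $X_k$ is a rational cocharacter of the derived group of $\Aut(E)_{k(X)}$, up to conjugation by its own parabolic subgroup $P_\xi$. Its conjugacy class is $\tp\xi\in\fa^+$, and $|\xi|:=|\tp\xi|$. It defines a descending filtration of $\fg(E)$ by subbundles, and we put
\[
 \deg\xi:=\frac1{|\Gamma|}\sum_m m\deg\gr^m\fg(E)\,.
\]
Reductions or parabolic subgroups are \emph{compatible} if the parabolic subgroups in question contain a common Borel subgroup.
\end{definition}

Pairwise compatible reductions are jointly compatible, and compatible reductions of the same type are equal. Any two reductions can be represented in a common maximal split torus, which defines their sum.

Let $P\subset\Aut(E)_{k(X)}$ be parabolic. Its Levi quotient is the automorphism group of a torsor $E_L$ over $k(X)$ under a standard Levi subgroup $L$. We define weighted reductions $\zeta$ of $E_L$ using cocharacters of $L\cap G_{\rm der}$. They have an $L$-dominant type $\tp_L\zeta\in\fa$, and a degree computed on the graded bundle $\gr_P\fg(E)$. We call $\zeta$ \emph{dominant} if $\tp_L\zeta\in\fa^+$. Representing $\xi$ in a torus of $P\cap P_\xi$ and projecting gives a reduction $\pr\xi$ of $E_L$. It describes the filtrations induced by $\xi$ on the $P$-graded pieces of representations. The map $\pr$ preserves compatibility and is additive on compatible reductions. If $P$ is identified with the standard parabolic subgroup with Levi factor $L$, every dominant $\zeta$ has a unique \emph{lift} which is compatible with $P$. Compatible dominant reductions have compatible lifts.

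\begin{lemma}\label{deg}
\begin{enumerate}
\item $\deg(\xi+\xi')\ge\deg\xi+\deg\xi'$, with equality if $\xi$ and $\xi'$ are compatible.
\item $\deg\pr\xi\ge\deg\xi$, with equality if $\xi$ is compatible with $P$.
\end{enumerate}
The same holds for reductions of $E_L$, and for reductions defined over $k(X')$.
\end{lemma}
\begin{proof}
A generic Borel subgroup extends to the reductive group scheme over $X'_k$. Let $\beta$ be the rational cocharacter such that the line bundle of each root $\alpha$ has degree $|\Gamma|\pa{\alpha,\beta}$. Then $\deg\xi=(\tp\xi,\beta)$ for all $\xi$ compatible with this Borel subgroup, which gives the equalities. If $F,F'$ are the filtrations of $\xi,\xi'$, the filtration by the subsheaves $\sum_{a+b\ge m}F^a\cap F'^b$ has degree $\deg\xi+\deg\xi'$. Its saturation is the filtration of $\xi+\xi'$, and (i) follows. For (ii), apply (i) to $\xi$ and a large multiple of a reduction with parabolic subgroup $P$.
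\end{proof}

We use two results on a reductive group scheme over $X'_k$, valid in all characteristics. It has a Borel subgroup whose simple root bundles have degrees bounded below in terms of the genus \cite[Satz 2.2.6]{Ha}; we call this a \emph{Harder reduction}. It also has a unique canonical reduction, whose type is upper semicontinuous, is unchanged on passing to the associated graded, and dominates the vectors $\beta$ of all Borel subgroups \cite{Beh,Sch}. Let $h(E)\ge0$ be the least number with $\deg\xi\le h(E)|\xi|$ for all $\xi$.

\begin{lemma}\label{HN}
If $h(E)>0$, there is $\xi\ne0$ with $\deg\xi=h(E)|\xi|$ whose associated graded has the same value of $h$. The torsors with given $\partial$ and $h\le c$ form a quasi-compact open substack of $\Bun_{\Fb}$.
\end{lemma}
\begin{proof}
The canonical reduction on $X'_k$, weighted by its type, maximizes $\deg\xi/|\xi|$. It is $\Gamma$-invariant and so descends to $k(X)$. This proves the first claim and openness. If $h\le c$ and $\partial$ is fixed, a Harder reduction has bounded degrees. Hence $V'(E)$ is filtered by line bundles of bounded degree, and $V(E)$ lies in a bounded family.
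\end{proof}

\subsection{Stability Parameters}
\begin{definition}
A \emph{parameter} is a linear form $\mu=\sum_{i\in\Delta}\delta_i\chi_i$ with real $\delta_i>0$, such that $1$ and the $\delta_i$ are linearly independent over $\QQ$, and $|\delta_i-\delta_j|\le1$ for $i,j$ in the same $\sigma$-orbit. Its \emph{depth} is $\delta:=\min\delta_i$. We put $\nu:=(q-1)\mu$.
\end{definition}

A parameter is not $\sigma$-invariant unless $\sigma$ acts trivially on $\Delta$. To obtain a stack over $\Fq$ we symmetrize it. Let $\Pi$ be the group of permutations of $\Delta$ preserving each $\sigma$-orbit, and put
\[
 \Phi(a):=\max_{p\in\Pi}\sum_i\delta_{p(i)}\pa{\chi_i,a}\,.
\]
The hyperplanes $\chi_i=\chi_j$, for $i,j$ in one orbit, cut $\fa^+$ into a rational fan, and $\Phi$ is linear on its cones. For a cone $\ka$ let $\Phi_\ka$ be the directional derivative of $\Phi$ at a relatively interior point of $\ka$. It is given by the same formula, with $p$ restricted to the permutations attaining the maximum on $\ka$. Thus $\Phi_\ka$ is increasing in each $\pa{\chi_i,a}$, we have $\Phi_\ka\le\Phi_{\ka'}$ if $\ka'$ is a face of $\ka$, and
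\begin{equation}\label{approx}
 \Phi_\ka(a)=\pa{\mu,a}+O(|a|)\,,\qquad \pa{\mu,\sigma a}=\pa{\mu,a}+O(|a|)\,.
\end{equation}
In the relative interior of each cone $\ka\neq0$ we fix a cocharacter $\la_\ka$, with $\la_{\sigma\ka}=\sigma\la_\ka$. By barycentric subdivision, every $a\in\fa^+$ is uniquely of the form
\begin{equation}\label{bary}
 a=\sum\ell_j\la_{\ka_j}\,,\qquad \ka_1\subsetneq\ka_2\subsetneq\cdots,\quad \ell_j\in\QQ_{>0}\,.
\end{equation}

The next lemma plays the role of the uniqueness of the subbundle of maximal defect in \cite{NV}. Let $M=L_J$, and let $E_M$ be a Levi torsor with its degree function as above. Put
\[
 \eps(\zeta):=\deg\zeta-\pa{\nu,\tp_M\zeta}\,,\qquad \rho(\zeta):=\pa{\rho_M,\tp_M\zeta}\,,
\]
where $\rho_M$ is the half sum of the positive roots of $M$. A \emph{vertex} is a reduction of type $\om_j$ with $j\notin J$. Let $e\ge0$ be the least number with $\eps\le e\rho$ on all vertices. Degrees of vertices are discrete and bounded above, so equality holds for some vertex if $e>0$.

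\begin{lemma}\label{extremal}
Let $b\ge1$, and suppose that the central reductions $\om_i$, $i\in J$, satisfy $|\eps(\om_i)|\le b$. Then $\eps(\zeta)\le e\rho(\zeta)+O(b|\zeta|)$ for all $\zeta$. If $\delta$ is large compared with $b$, any two vertices with $\eps\ge e\rho-b$ are compatible. The same holds over $k(X')$ with the absolute root system, if $\nu$ is extended $\Gamma$-invariantly.
\end{lemma}
\begin{proof}
The first claim holds because $\eps$ and $\rho$ are linear on chambers. If the vertices $\zeta,\zeta'$ are incompatible, then $\tp_M\zeta+\tp_M\zeta'-\tp_M(\zeta+\zeta')$ is a non-zero, non-negative combination of simple coroots of $M$, taken from a fixed finite set. By Lemma \ref{deg}, (i), there is a fixed $c>0$ with
\[
 \eps(\zeta+\zeta')\ge\eps(\zeta)+\eps(\zeta')+c\delta\ge e\rho(\zeta+\zeta')-2b+c\delta\,.
\]
For large $\delta$ this contradicts the first claim.
\end{proof}

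\section{Moduli of Torsors on Chains}\label{s2}
\subsection{Chains}
Given functions $t_1,\dots,t_n$ on a scheme $S$, let $C$ be obtained from the curves $\{a_jb_j=t_j\}\subset\mathbb A^2_S$ by gluing along $b_ja_{j+1}=1$. The group $\Gm$ acts with weight $1$ on the $a_j$ and weight $-1$ on the $b_j$. We call $\fc:=[C/\Gm]$ a \emph{chain}. It has open sections $o_0,\dots,o_n$, where $o_{j-1}=\{a_j=1\}$ and $o_j=\{b_j=1\}$. It is the union of $n$ \emph{pieces} $[\{a_jb_j=t_j\}/\Gm]$, glued along $o_1,\dots,o_{n-1}$. A piece with invertible $t_j$ is just $S$ and may be omitted. For $n=0$ we have $C=\Gm$ and $\fc=S$.

The pointed $\Gm$-curves $(C,o_0)$ which are \'etale locally of this form are classified by the stack $\fT$ of expanded degenerations \cite{ACFW}. It is algebraic with separated diagonal of finite type, and it has the \'etale charts $[\mathbb A^n/\Gm^n]$ with coordinates $t_j$.

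Pairs of a chain $\fc$ and a $\GG$-torsor $\EE$ on $X\times\fc$ form an algebraic stack, locally of finite type and with affine diagonal over $\fT$. Indeed, each piece is flat over $S$ with good moduli space $S$, so its stack of maps to $\Bun$ has these properties \cite[\S5.1]{HLP}, and we take the fiber product over the sections $o_j$. We write $E_j:=\EE|_{o_j}$ and call $E_0$ and $E_n$ the \emph{ends}.

\subsection{Admissible Torsors}
Let $S=\Spec k$ and $t_1=\dots=t_n=0$. The restriction of $\EE$ to the $j$-th node is a torsor $\gr_j$ with an action of $\Gm$. Over $k(X)$ this action has a dominant type $\la_j\in X_*(A)$, the \emph{label} of the node. By the Rees construction, $V(E_{j-1})$ has a descending and $V(E_j)$ an ascending filtration by subbundles, both with associated graded $V(\gr_j)$. Generically these come from reductions of $E_{j-1}$ to $P_{\la_j}$ and of $E_j$ to $P_{\la_j}^-$. We put
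\[
 \gamma_j:=\sum_m m\deg V(\gr_j)^m\,.
\]

\begin{definition}
The torsor $\EE$ is \emph{straight} if $P_{\la_1}\supset\dots\supset P_{\la_n}$ and, for $0<j<n$, the Lie algebras of the two parabolic subgroups of $\Aut(E_j)_{k(X)}$ span its Lie algebra. It is \emph{admissible} if moreover $\la_j=\la_{\ka_j}$ for cones $\ka_1\subset\dots\subset\ka_n$, and the pairs $(\ka_j,\gamma_j)$ are pairwise distinct.
\end{definition}

On a chain over an $\Fb(X)$-algebra, the \emph{standard} $G$-torsor with labels $\la_j$ is trivial on each curve $a_jb_j=t_j$, with $\Gm$ acting through $\la_j$, and is glued by the identity along the $o_j$. Where $t_j$ is invertible, it identifies $E_j$ with $E_{j-1}$ by $\la_j(t_j)^{-1}$.

\begin{lemma}\label{normal}
Let $\OO$ be a complete noetherian local $\Fb(X)$-algebra with residue field $k(X)$, and let the $t_j$ lie in its maximal ideal. A $G$-torsor on $\fc$ with straight special fiber is standard.
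\end{lemma}
\begin{proof}
On one piece, the isomorphisms with the standard torsor form a smooth affine scheme over the piece. It has a section over the closed point $B\Gm$. This section lifts to all thickenings since $\Gm$ is linearly reductive, and it is algebraic by coherent completeness \cite[Theorem 1.3]{AHR}.

Suppose that the torsor is standard on the pieces $j+1,\dots,n$, and let $g\in G(\OO)$ glue the piece $j$ to them. By straightness $g$ lies in the open cell $U_{\la_j}P^-_{\la_j}$, say $g=up$. The element $p$ extends from $o_j$ to an automorphism over the piece $j$. Since all labels are dominant, $u\in U(\OO)$ extends from $o_j$ to an automorphism over the pieces $j+1,\dots,n$. So we may take $g=1$, and we conclude by descending induction.
\end{proof}

Admissibility is a constructible condition. By Lemma \ref{normal} it is stable under generization, because $\la_j$ and $\gamma_j$ are locally constant on $t_j=0$. Hence it is open.

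Let $\EE$ be straight over $k$ and put $L:=L_{\la_n}$. An automorphism of the standard torsor over $k(X)$ is a tuple $(g_0,\dots,g_n)$ such that $g_{j-1}\in P_{\la_j}$ and $g_j\in P^-_{\la_j}$ have the same image in $L_{\la_j}$. For $0<j<n$ this forces $g_j\in L_{\la_j}$. It follows that $g_0\in P_{\la_n}$ and $g_n\in P_{\la_n}^-$ have the same image in $L$. We therefore obtain canonical parabolic subgroups $P$ of $\Aut(E_0)_{k(X)}$ and $P'$ of $\Aut(E_n)_{k(X)}$ with a common Levi torsor $E_L$. We denote the two projections to reductions of $E_L$ by $\pr,\pr'$, and the two degree functions on reductions of $E_L$ by $\deg_L,\deg'_L$. For $n=0$ we take $L=G$.

\begin{lemma}\label{mono}
Let $\EE$ be straight over $k$.
\begin{enumerate}
\item If $\la_j=\la_{j+1}$, then $\gamma_j\ge\gamma_{j+1}$. In the case of equality, the generic action of $\Gm$ on $E_j$ given by $\la_j$ in the standard form extends over $X_k$.
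\item Let $n>0$ and let $\zeta$ be a dominant reduction of $E_L$. Choose a standard form in which $\zeta$ is an element of $\fa^+$, and let $\zeta_j$ be the reduction of $E_j$ given by that element. Then
\[
 \deg_L\zeta=\deg\zeta_0\ge\deg\zeta_1\ge\dots\ge\deg\zeta_{n-1}=\deg'_L\zeta\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The two filtrations of $V(E_j)$ are generically opposite, so the maps $F^{\ge m}\to V(E_j)/F_{<m}$ are injective maps of bundles of equal rank. Summing degrees gives the inequality. Equality means that they are all isomorphisms. Then the generic grading extends to $V(E_j)$, and the action extends to $E_j$ because $\GG$ is closed in $\GL(V)$.

(ii) For $0<j<n$ the reductions $\zeta_{j-1}$ and $\zeta_j$ have the same projection to $\gr_j$, and $\zeta_{j-1}$ is compatible with $P_{\la_j}$. Now apply Lemma \ref{deg}, (ii).
\end{proof}

Let $\fp'\subset\ad E_n$ be the subbundle with generic fiber $\Lie P'$.

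\begin{lemma}\label{coh}
Let $\EE$ be straight over $k$, and let $N\subset X$ be a finite subscheme such that $H^1(X_k,(\ad E_n/\fp')(-N))=0$. Then $H^2(X\times\fc,\ad\EE(-N))=0$, and the restriction
\[
 H^1(X\times\fc,\ad\EE(-N))\to H^1(X_k,\ad E_n(-N))
\]
is surjective.
\end{lemma}
\begin{proof}
We may assume $n>0$. Let $\mathcal R^i$ be the direct images of $\ad\EE(-N)$ on $X_k$. They are computed by the two-term Mayer--Vietoris complex of the pieces, so they are coherent and vanish for $i\ge2$. Over $k(X)$ the bundle $\ad\EE$ is a sum of line bundles with weights $\pa{\alpha,\la_j}$ at the nodes, where $\alpha$ is a root or zero.

If $\alpha\ge0$, the sections on the $j$-th piece form a line. It restricts isomorphically to $o_{j-1}$, and its restriction to $o_j$ is non-zero exactly if $\pa{\alpha,\la_j}=0$. So $H^1=0$, and the global sections generate the fiber at $o_n$ exactly if $\pa{\alpha,\la_n}=0$. If $\alpha<0$, then by symmetry $H^1=0$ and the global sections generate the fiber at $o_n$.

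Thus $\mathcal R^1$ is a torsion sheaf, and $H^2=H^1(X_k,\mathcal R^1)=0$. Moreover, the cokernel of $\mathcal R^0\to\ad E_n(-N)$ is $(\ad E_n/\fp')(-N)$ modulo torsion. Hence already $H^1(X_k,\mathcal R^0)$ surjects onto $H^1(X_k,\ad E_n(-N))$.
\end{proof}

\subsection{Degenerations}\label{ss:models}
Let $R=k[[\pi]]$, with fraction field $K$ and valuation $v$, and let $E$ be a $\GG$-torsor on $X_K$. We allow finite extensions of $K$ throughout, keeping the normalization of $v$. Let $\OO$ be the completed local ring of $X_R$ at the generic point of $X_k$. A \emph{model} of $E$ is an extension of $E|_{\OO[1/\pi]}$ to a $G$-torsor over $\OO$. Let $\BB$ be the set of models over all finite extensions of $K$.

A trivialization of $E$ over $\OO[1/\pi]$ gives a model $x_0$ and an \emph{apartment} $\{x_a\mid a\in X_*(A)_\QQ\}$, where $x_{v(c)\la}:=\la(c)^{-1}x_0$. By the Cartan decomposition any two models are of the form $x=x_0$, $y=x_a$ for a unique dominant $a=:d(x,y)$. If $b$ and $a-b$ are dominant, then $x_b$ depends only on $x$, $y$ and $b$, since it lies in the enclosure of $x$ and $y$ \cite[I]{BT}. In particular, segments are well defined. A segment $s\mapsto x_{s\la}$ with $\la\in\fa^+$ has a \emph{direction}, namely the reduction given by $\la$ on the special fiber of $x$. Every weighted reduction occurs in this way.

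The trivialization adapted to $x$ and $y$ can be chosen over $K(X)$. Indeed, $E$ is trivial over $K(X)$ after a finite extension of $K$. If $T$ is the centralizer of $A$, we have $G=UU^-UT$ on points with values in $\OO$ and in $\OO[1/\pi]$ \cite[XXVI, 5.2]{SGA}. Also $T(\OO[1/\pi])$ is generated by $T(\OO)$ and the $\la(\pi)$. So it suffices to approximate points of the affine spaces $U$ and $U^-$.

An \emph{extension} of $E$ is a torsor $\EE$ on $X\times\fc$ with generic fiber $E$, where $\fc$ is a chain over $R$ with $\fc_K=\Spec K$. Its restrictions $E_j$ define models.

\begin{lemma}\label{segment}
Let $d(x,y)=\ell\la$ with $\ell\ge0$ and a dominant cocharacter $\la$. There is an extension of $E$ with ends $x$ and $y$ whose special fiber is straight, has all labels equal to $\la$, and satisfies $\gamma_1>\dots>\gamma_n$. Every model $x$ comes from a unique torsor $E_x$ on $X_R$ extending $E$.
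\end{lemma}
\begin{proof}
There is a generically trivialized torsor $E^A$ on $X_{\Fb}$ to which the generic action of $A$ extends. It is trivial over a dense open subset. At each remaining place we glue by an element conjugating $A$ into a maximal split torus whose apartment contains the facet of $\GG$.

A trivialization over $K(X)$ adapted to $x$ and $y$ identifies $E$ with $E^A$ away from a divisor, whose closure in $X_R$ we call $D$. So $E$ gives a $K$-point $z$ of the Grassmannian of modifications of $E^A$ along $D$. By ind-projectivity $\la(c)z$ extends to an integral point for every $c\in K^\times$. The resulting torsor on $X_R$ has the model $x_{v(c)\la}$. This gives $E_x$ and settles the case $x=y$. Uniqueness holds because sections of an affine scheme over a normal base extend across codimension two.

Using $V$ and Pl\"ucker coordinates, embed the closure of the orbit of $z$ equivariantly in a projective space over $R$. Write $\la(c)z=[\sum c^mz_m]$ with $z_m$ of weight $m$. Let $0=s_0<\dots<s_n=\ell$ be the end points and the break points of the function $\min_m(v(z_m)+ms)$ on $[0,\ell]$. Take a chain with $v(t_j)=s_j-s_{j-1}$ and put $c=a_1$. On $[s_{j-1},s_j]$ a single weight $m_j$ attains the minimum. Divide by $c^{m_j}$ times a coordinate of $z_{m_j}$ of least valuation. Then one coordinate is $1$, and all others are integral multiples of powers of $a_j$ or of $b_j$. So the orbit map extends equivariantly to $C$.

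Let $\EE$ be the pullback of the universal torsor. Over $\OO$ it is standard with labels $\la$. For $0<j<n$ at least two weights attain the minimum at $s_j$, so the image of the closed point of $o_j$ is not fixed by $\la$. Lemma \ref{mono}, (i), gives $\gamma_j>\gamma_{j+1}$.
\end{proof}

Fix bases of the $K$-lines $\det R\Gamma(X_K,V(E))$ and $\det R\Gamma(X'_K,\fg(E))$. The torsor $E_x$ defines a lattice in each. Let $\Theta_V(x)$ and $|\Gamma|\,\Theta(x)$ be the valuations of their generators. For an extension with straight special fiber and labels in $\fa$, both determinants are line bundles on $\fc$. By Riemann--Roch their weights at the $j$-th node are $\gamma_j$ and $|\Gamma|\deg\xi_j$, where $\xi_j$ is the reduction of type $\la_j$ of the special fiber of $E_{j-1}$. Hence on the $j$-th segment, parametrized by $[0,v(t_j)]$,
\begin{equation}\label{slopes}
 \Theta_V\text{ has slope }-\gamma_j\,,\qquad \Theta\text{ has slope }-\deg\xi_j\,.
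\end{equation}
Together with Lemmas \ref{segment} and \ref{mono}, (ii), this gives:

\begin{corollary}\label{convex}
On a segment with direction $\xi$ the function $\Theta$ is convex and piecewise linear, with initial slope $-\deg\xi$.
\end{corollary}

\begin{proposition}\label{extension}
If $d(x,y)\in\fa$, there is an extension of $E$ with ends $x$ and $y$ and admissible special fiber. It is unique up to isomorphism.
\end{proposition}
\begin{proof}
Write $d(x,y)$ as in \eqref{bary}. The partial sums define a polygonal path from $x$ to $y$ which does not depend on the apartment. For existence, apply Lemma \ref{segment} to each of its edges and glue.

Conversely, by Lemma \ref{normal} the models $E_j$ of an admissible extension lie in order on this path, at distances $v(t_j)\la_j$. By \eqref{slopes} and admissibility, those with $0<j<n$ are exactly the points where the direction of the path or the slope of $\Theta_V$ changes. So these models and the $v(t_j)$ are determined. Two such extensions therefore live on the same normal scheme $X\times C$, and the isomorphism of their generic fibers extends over all points of codimension one. Hence it extends everywhere.
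\end{proof}

\section{Moduli of Broken Shtukas}\label{s3}
\subsection{Stable Broken Shtukas}
Let $I$ be a finite set and $\Gr\to X^I$ the Beilinson--Drinfeld Grassmannian of $\GG$. A \emph{bound} consists of a scheme $B$ of finite type over $X^I$, a proper $B$-scheme $Z$ with an action of a jet group $\GG_r$, and a morphism $Z\to\Gr$ over $X^I$ which is equivariant for the positive loop group. Here $\GG_r$ is the Weil restriction of $\GG$ along $r$ times the sum of the legs. Schubert varieties, their convolution products and their equivariant resolutions are examples. We fix a bound and put $\Hk:=[Z/\GG_r]$.

Given $S\to B$ and a torsor $E''$ on $X\times S$, a section of the twist of $Z$ by $E''$ defines a torsor isomorphic to $E''$ away from the legs. We call this datum a \emph{$Z$-modification} of $E''$.

\begin{definition}
A \emph{broken shtuka} over a $B$-scheme $S$ consists of a chain $\fc$ over $S$, a torsor $\EE$ on $X\times\fc$ with admissible geometric fibers, a $Z$-modification of $\tau^*E_0$, and an isomorphism of the modified torsor with $E_n$.
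\end{definition}

Broken shtukas form an algebraic stack, locally of finite type over $B$, with separated diagonal of finite type and affine stabilizers. The open substack where $\fc$ has no node is the usual stack $\Sht$ of shtukas bounded by $Z$.

Consider a broken shtuka over $k$. Pullback by $\tau$ and the modification give a bijection $\phi$ from reductions of $E_0$ to reductions of $E_n$. It preserves sums and compatibility, and since $Z$ is of finite type,
\begin{equation}\label{phi}
 \tp\phi\xi=\sigma\tp\xi\,,\qquad\deg\phi\xi=\deg\xi+O(|\xi|)\,.
\end{equation}
Represent $\pr\xi$ and $\pr'\phi\xi$ in a common maximal split torus of $\Aut(E_L)$ and put
\[
 w(\xi):=\tp_L\bigl(q\pr'\phi\xi-\pr\xi\bigr)\in\fa\,.
\]
Then $(q-1)|\xi|\le|w(\xi)|\le(q+1)|\xi|$. The vector $w(\xi)$ records Hilbert--Mumford weights. At the $j$-th node, the highest graded piece of $V_i(\gr_j)$ is a quotient of $V_i(E_j)$ and a subbundle of $V_i(E_{j-1})$. Composing these maps gives $u_i\colon V_i(E_n)\to V_i(E_0)$. In the standard form, $u_i$ is the projection onto the part of $V_i$ on which $\la_n$ has the highest weight. The weights of this part have the same convex hull as the orbit of $\chi_i$ under the Weyl group of $L$. Therefore
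\begin{equation}\label{HM}
 \pa{\chi_i,w(\xi)}=\min\bigl\{c\bigm| u_i(F^m_{q\phi\xi})\subset F_\xi^{m-c}\text{ for all }m\bigr\}\,.
\end{equation}
In particular, $w(\xi)$ is independent of the torus.

\begin{definition}
Let $\ka:=\ka_n$, or $\ka:=0$ if $n=0$. A broken shtuka over $k$ is \emph{$\mu$-stable} if
\[
 \deg\xi<\Phi_\ka(w(\xi))
\]
holds for every weighted reduction $\xi\ne0$ of $E_0$.
\end{definition}

Equality never occurs here, because $\deg\xi$ and $w(\xi)\neq0$ are rational while $1$ and the $\delta_i$ are linearly independent. Let $\bSht^\mu$ be the stack of broken shtukas with $\mu$-stable geometric fibers, and put $\Sht^\mu:=\bSht^\mu\cap\Sht$.

\begin{theorem}\label{main}
Let $\GG$ be a parahoric model of any connected reductive group over $F$, and let $Z\to B$ be any bound. For every parameter $\mu$ of sufficiently large depth the following holds.
\begin{enumerate}
\item $\bSht^\mu$ is an algebraic stack with finite diagonal. It is a disjoint union of stacks proper over $B$, and is itself proper over $B$ if $G$ is semisimple.
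\item The morphism $\bSht^\mu\to\Hk\times\fT$ is smooth. Thus, locally in the smooth topology, $\bSht^\mu$ is $Z\times\mathbb A^n$ and the complement of $\Sht^\mu$ is given by $t_1\cdots t_n=0$. If $Z$ is smooth over $B$, then so is $\bSht^\mu$, and the boundary is a relative normal crossings divisor.
\item There is a constant $c$, independent of $\mu$, such that $\Sht^\mu$ contains all shtukas with $\deg\xi\le\pa{\nu,\tp\xi}-c|\xi|$ for all $\xi$, and all its points satisfy $\deg\xi\le\pa{\nu,\tp\xi}+c|\xi|$. If $\sigma$ acts trivially on $\Delta$, one can take $c=0$.
\end{enumerate}
\end{theorem}

By (iii), $\Sht^\mu$ is the Harder--Narasimhan truncation at $\nu$, up to a bounded error if $\sigma$ moves $\Delta$. Every quasi-compact open substack of $\Sht$ lies in $\Sht^\mu$ once $\mu$ is deep enough. The proof occupies the rest of this section.

\subsection{Openness}
\begin{proposition}\label{open}
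The $\mu$-stable broken shtukas form an open substack, defined over $\Fq$.
\end{proposition}
\begin{proof}
Consider a family of finite type with constant labels. By \eqref{HM}, on the reductions compatible with a given Borel subgroup each $\pa{\chi_i,w(\xi)}$ is a maximum of linear forms in $\tp\xi$ from a fixed finite set. Hence $\Phi_\ka(w(\xi))-\deg\xi$ is linear on the cones of a fixed rational fan, and only finitely many types need to be tested. A destabilizing reduction of such a type has degree bounded below. Such reductions are $\Gamma$-invariant sections of bounded degree of a flag bundle over $X'$, so they form a family of finite type. Thus instability is a constructible condition, unaffected by extensions of $k$.

Now take a family over $R$ whose generic fiber is destabilized by $\xi$. By properness of the flag variety, $\xi$ extends over $\OO$ and specializes to a reduction $\bar\xi$. Saturation shows $\deg\bar\xi\ge\deg\xi$. In a standard form over $\OO$, consider the endomorphism of $V_i$ which is $\prod_jt_j^{\pa{\chi_i-\chi,\la_j}}$ on the weight space of $\chi$. It gives $u_i$ on both fibers, up to a non-zero scalar. So \eqref{HM} shows $\pa{\chi_i,w(\bar\xi)}\le\pa{\chi_i,w(\xi)}$. The cone $\ka$ of the generic fiber is a face of that of the special fiber. Hence $\bar\xi$ is destabilizing, and stability is open.

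Finally, $\Phi$, the $\chi_i$ and the $\la_\ka$ are compatible with $\sigma$, so admissibility and stability are Galois invariant.
\end{proof}

\subsection{The Main Estimate}
We fix a $\mu$-stable broken shtuka over $k$ and write $L=L_J$. By \eqref{approx}, stability implies
\begin{equation}\label{test}
 \deg\xi\le\pa{\mu,w(\xi)}+O(|\xi|)\,.
\end{equation}

\begin{lemma}\label{step1}
For $i\in J$, both $\deg_L\om_i$ and $\deg_L'\om_i$ are equal to $\pa{\nu,\om_i}+O(1)$.
\end{lemma}
\begin{proof}
Let $\xi$ be the lift to $E_0$ of the central reduction $\om_i$. Then $w(\xi)+\om_i$ is Weyl conjugate to $q\om_{\sigma i}$, and \eqref{test} gives $\deg_L\om_i\le\pa{\nu,\om_i}+O(1)$.

Next let $\xi$ be such that $\phi\xi$ is $-\om_i$ in the standard form of $E_n$. Then $\deg\xi=-\deg'_L\om_i+O(1)$, and $w(\xi)+q\om_i$ is Weyl conjugate to $\om_{\sigma^{-1}i}$. So \eqref{test} gives $\deg'_L\om_i\ge\pa{\nu,\om_i}-O(1)$. Finally, $\deg_L'\om_i\le\deg_L\om_i$ by Lemma \ref{mono}, (ii).
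\end{proof}

Whenever $\pr'\phi\xi$ is dominant, let $\psi\xi$ be its lift to $E_0$. Where it is defined, $\psi$ preserves compatibility and acts on types by $\sigma$. Lemmas \ref{deg} and \ref{mono} and \eqref{phi} give
\begin{equation}\label{psi}
 \deg\psi\xi=\deg_L\pr'\phi\xi\ge\deg'_L\pr'\phi\xi\ge\deg\phi\xi\ge\deg\xi-O(|\xi|)\,.
\end{equation}

\begin{proposition}\label{estimate}
Let $N\subset X$ be a finite subscheme. If $\delta$ is large in terms of $\deg N$, then $H^1(X_k,(\ad E_n/\fp')(-N))=0$.
\end{proposition}
\begin{proof}
Let $m_0$ be the order of $\sigma$ on $\Delta$, let $\bar J$ be the union of the $\sigma$-orbits meeting $J$, and put $M:=L_{\bar J}\subset L$.

\emph{Step 1: a $\psi$-invariant parabolic subgroup.} For $i\in J$ let $\xi_{i,0}$ be the lift of $\om_i$. We claim that $\xi_{i,l}:=\psi^l\xi_{i,0}$ is defined for $l\le m_0$, and that all these reductions are compatible. Assume this for $l\le s$, where $s<m_0$. The reductions $\theta_{i,l+1}:=\pr'\phi\xi_{i,l}$ of $E_L$, for $i\in J$ and $l\le s$, are then compatible with each other and with the central $\om_i$. For $\xi:=\sum_{l\le s}q^l\xi_{i,l}$ the difference defining $w(\xi)$ telescopes:
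\[
 w(\xi)=q^{s+1}\tp_L\theta_{i,s+1}-\om_i\,.
\]
By Lemma \ref{step1} and \eqref{psi} we have $\deg\xi\ge(q^{s+1}-1)\pa{\mu,\om_i}-O(1)$. So \eqref{test} gives
\[
 \pa{\mu,\tp_L\theta_{i,s+1}}\ge\pa{\mu,\om_{\sigma^{s+1}i}}-O(1)\,.
\]
Now $\tp_L\theta_{i,s+1}$ is a Weyl conjugate of $\om_{\sigma^{s+1}i}$, and on every non-dominant conjugate $\mu$ is smaller by at least a fixed multiple of $\delta$. Hence $\theta_{i,s+1}$ is dominant, which proves the claim.

The reduction $\xi_{i,m_0}$ has type $\om_i$, so it equals $\xi_{i,0}$. Along this cycle all inequalities in \eqref{psi} are therefore equalities up to $O(1)$. Thus
\begin{equation}\label{central}
 \deg_L\theta_{i,l}\ \text{ and }\ \deg'_L\theta_{i,l}\ \text{ are equal to }\ \pa{\nu,\om_{\sigma^li}}+O(1)\,.
\end{equation}
Let $\bar P\subset P$ be the intersection of the parabolic subgroups of the $\xi_{i,l}$. It has Levi factor $M$.

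Let $\xi$ be compatible with $\bar P$, and choose a chamber of reductions containing $\xi$ and the $\xi_{i,l}$. Under $\tp_L\pr'\phi$ this chamber is mapped onto an $L$-dominant Weyl translate $y\fa^+$. By what we have shown, $y$ fixes $\om_j$ for all $j\in\bar J\supset J$. So $y$ lies in the Weyl group of $L$, and hence $y=1$. Therefore $\psi\xi$ is defined, and it is again compatible with $\bar P$.

\emph{Step 2: the instability of the Levi torsor.} Let $E_M$ be the Levi torsor of $(E_0,\bar P)$. Its vertices correspond, with the same degrees, to the reductions of $E_0$ of type $\om_j$, $j\notin\bar J$, which are compatible with $\bar P$. By \eqref{central}, Lemma \ref{extremal} applies with $b=O(1)$. We show that $e=O(1)$.

Suppose $e>0$, and let $\xi$ be a vertex with $\eps(\xi)=e\rho(\xi)$. Since $\bar J$ is $\sigma$-stable, $\rho(\psi\xi)=\rho(\xi)$. By \eqref{psi} and \eqref{approx} we have $\eps(\psi^l\xi)\ge e\rho(\xi)-O(1)$ for $l\le m_0$. By Lemma \ref{extremal} these vertices are compatible, and in particular $\psi^{m_0}\xi=\xi$. The sum $\xi^*:=\sum_{l<m_0}\psi^l\xi$ satisfies $\pr'\phi\xi^*=\pr\xi^*$, so that $w(\xi^*)=(q-1)\tp\xi^*$. Now \eqref{test} yields
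\[
 m_0\,e\rho(\xi)-O(1)\le\eps(\xi^*)\le O(1)\,,
\]
as desired.

\emph{Step 3: passage to $X'$.} The image of $\bar P$ in $\Aut(E_L)$ defines a parabolic subgroup of $P'$ with the same Levi torsor $E_M$. This gives a second degree function on reductions of $E_M$. Let $\eps'$ be the corresponding function $\eps$. On central reductions $\eps'(\zeta)=O(|\zeta|)$ by \eqref{central}, and on vertices $\eps'\le\eps$ by Lemma \ref{mono}, (ii). By Step 2,
\begin{equation}\label{levi}
 \eps'(\zeta)\le O(|\zeta|)
\end{equation}
for all reductions $\zeta$ of $E_M$. This remains true for reductions over $k(X')$. For central ones it follows by averaging over $\Gamma$. If the number $e$ for $\eps'$ over $k(X')$ is positive, the $\Gamma$-conjugates of a vertex attaining it are compatible by Lemma \ref{extremal}. Their sum descends to $k(X)$, so \eqref{levi} bounds this $e$ as well.

\emph{Step 4: positivity.} We use absolute roots and view $\nu$ as a cocharacter by means of the Killing form. Choose a Harder reduction of the Levi quotient, of type $M$, of the parabolic subgroup from Step 3, and let $\beta$ be its degree vector. Then $\beta$ is $M$-dominant up to $O(1)$. By \eqref{levi}, $\nu-\beta$ is a non-negative combination of simple coroots of $M$ up to $O(1)$.

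Let $\alpha$ be a positive root which is not a root of $M$, and let $\alpha_-$ be its $M$-antidominant conjugate under the Weyl group of $M$. Then $\alpha_-$ is still a positive root, and
\[
 \pa{\alpha,\beta}\ge\pa{\alpha_-,\beta}-O(1)\ge\pa{\alpha_-,\nu}-O(1)\ge c\delta-O(1)
\]
with a fixed $c>0$. The quotient of $\fg(E_n)$ by the subbundle with generic fiber $\Lie P'$ is filtered by line bundles of degree $|\Gamma|\pa{\alpha,\beta}$ for such roots $\alpha$. It contains the pullback of $\ad E_n/\fp'$ with bounded colength. Hence every quotient line bundle of $\ad E_n/\fp'$ has degree at least $c\delta-O(1)$. Serre duality completes the proof.
\end{proof}

\subsection{Boundedness}
\begin{proposition}\label{bounded}
The $\mu$-stable broken shtukas with given $\partial(E_0)$ form a quasi-compact stack.
\end{proposition}
\begin{proof}
Here bounds may depend on $\mu$. Stability bounds $h(E_0)$, so $E_0$ lies in a bounded family by Lemma \ref{HN}. The same is then true of $E_n$. If $\om_i$ occurs in $\la_j$, then $i\in J$, and Lemmas \ref{step1} and \ref{mono}, (ii), bound the degree of $\om_i$ on $\gr_j$. Together with $\partial$, these degrees determine the degrees of the weight spaces of $V'(\gr_j)$, and hence of $V(\gr_j)$, up to a bounded error. So the pairs $(\ka_j,\gamma_j)$ lie in a finite set. As they are distinct, $n$ is bounded.

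If $V(E_j)$ lies in a bounded family, so does its filtration, whose steps have bounded degrees. Then $V(\gr_j)$ is bounded, and so is the successive extension $V(E_{j-1})$. By descending induction the bundles $V(\EE)$ on $X\times\fc$ form a bounded family. Their reductions to $\GG$ are sections of a quasi-affine bundle of finite type, so they form a family of finite type as well. The remaining data are of finite type.
\end{proof}

\subsection{The Local Structure}
Let $N\subset X$ be a finite subscheme, and assume that $B$ maps to $(X\setminus N)^I$. Let $\mathcal C_N$ be the algebraic stack over $\Fq$ classifying a chain $\fc$, a $\GG$-torsor on $N\times\fc$, and an isomorphism of its last end with $\tau^*$ of its first end. For $N=\varnothing$ this is $\fT$.

\begin{proposition}\label{smooth}
If $\delta$ is large in terms of $\deg N$, then $\bSht^\mu\to\Hk\times\,\mathcal C_N$ is smooth.
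\end{proposition}
\begin{proof}
Let $S_0\subset S$ be a small extension of local Artin schemes with residue field $k$. Suppose that a stable broken shtuka over $S_0$ and a lift of its image to $S$ are given. The Frobenius of $S$ factors through $S_0$. So $E'':=\tau^*E_0$ is already defined over $S$, independently of how $E_0$ will be lifted.

The given point of $\Hk(S)$ contains a $\GG_r$-torsor. Since $\GG_r$ is smooth, its identification with the restriction of $E''$ extends from $S_0$ to $S$. This gives a $Z$-modification $E'$ of $E''$ lifting $E_n$. As $E'|_N=E''|_N$, the given point of $\mathcal C_N(S)$ identifies $E'|_N$ with the last end of the given torsor on $N\times\fc$.

It remains to lift $\EE$ with prescribed restriction to $N\times\fc$ and with last end $E'$. The obstruction to a lift with the first property lies in $H^2(\ad\EE(-N))$, computed on the closed fiber, and such lifts form a torsor under $H^1(\ad\EE(-N))$. The difference between the last end of a lift and $E'$ lies in $H^1(X_k,\ad E_n(-N))$. So Lemma \ref{coh} and Proposition \ref{estimate} provide the lift.
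\end{proof}

\subsection{Stable Reduction}
Let $R$ and $K$ be as in \S\ref{ss:models}, let $\Spec R\to B$ be a morphism, and let $E$ be a $\mu$-stable shtuka over $K$. Pullback by $\tau$ and the generic isomorphism of $\tau^*E$ with $E$ define a map $\phi\colon\BB\to\BB$. It takes a segment with direction $\xi$ to a segment with direction $q\phi\xi$, and $d(\phi x,\phi y)=q\sigma d(x,y)$. We put
\[
 \BB^0:=\{x\in\BB\mid d(x,\phi x)\in\fa\}\,,\qquad f(x):=\Theta(x)+\Phi(d(x,\phi x))\,.
\]
Translation by a central rational cocharacter does not change the adjoint torsor of $E_x$ or the value of $f$. The central part of $d$ is additive and $q\sigma-1$ is invertible. Hence every model has a unique central translate in $\BB^0$, and $d(x,y)\in\fa$ for $x,y\in\BB^0$.

\begin{lemma}\label{derivative}
Up to finite extensions of $K$, the isomorphism classes of broken shtukas over $R$ extending $E$ correspond to the points $x\in\BB^0$, by $E_0=E_x$. The function $f$ is convex and piecewise linear on segments in $\BB^0$. Its derivative at $x$ in the direction $\xi$ is $\Phi_\ka(w(\xi))-\deg\xi$, computed on the special fiber.
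\end{lemma}
\begin{proof}
Since $Z$ is proper, the modification extends uniquely to a $Z$-modification of $\tau^*E_x$. The modified torsor is $E_{\phi x}$. So the first claim is Proposition \ref{extension}.

The number $n_i(x):=\pa{\chi_i,d(x,\phi x)}$ is the logarithmic operator norm of the identity of $V_i(E)$, from the lattice $\phi x$ to the lattice $x$. Let $x_s$ be a segment with direction $\xi$. Take weight bases for the segments $\phi x_s$ and $x_s$, with weights $m'_b$ and $m_a$, and let $(g_{ab})$ be the matrix of the identity. Then
\[
 n_i(x_s)=\max_{a,b}\bigl(s(m'_b-m_a)-v(g_{ab})\bigr)\,.
\]
This is convex. Only the entries of least valuation contribute to the initial slope. By Lemma \ref{normal}, the reduction of the rescaled matrix is $u_i$. So the slope is $\pa{\chi_i,w(\xi)}$ by \eqref{HM}. Finally, $\Phi$ is convex and increasing in the $n_i$, and $d(x,\phi x)=\sum v(t_j)\la_{\ka_j}$ lies in the relative interior of $\ka$. Now apply Corollary \ref{convex}.
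\end{proof}

Since this derivative never vanishes for $\xi\ne0$, the extension given by $x$ is stable if and only if $x$ minimizes $f$. In that case $x$ is the only minimizer in $\BB^0$. The space $\BB$ is not complete, so the existence of a minimizer needs an argument.

\begin{proposition}[Stable Reduction]\label{minimum}
The function $f$ attains its minimum.
\end{proposition}
\begin{proof}
Let $\BB_c$ be the set of models $x$ such that the special fiber of $E_x$ has $h\le c$. We first show that $f$ attains its minimum on $\BB_c$ whenever this set is non-empty.

By Lemma \ref{HN} there is an affine scheme $Y$ of finite type over $\Fb$ with a smooth morphism to $\Bun_{\Fb}$ whose image is $\{h\le c,\ \partial=\partial(E)\}$. The fiber $H$ over $E$ is a smooth affine $K$-scheme. By Nagata's theorem it is a dense open subscheme of a normal scheme $\bar H$ which is proper over $Y_R$. Let $\mathcal F$ be the torsor on $X\times\bar H$ pulled back from $Y$. Over $H$ it is identified with $E$. Call a point of $\bar H$ with values in a finite extension of $R$ and generic point in $H$ a \emph{section}. Pulling back $\mathcal F$ along sections gives exactly the models in $\BB_c$, because $Y$ is a smooth atlas and $\bar H$ is proper over $Y_R$.

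We express $f$ by a divisor. The line bundle $\det R\Gamma(X',\fg(\mathcal F))$ is trivialized over $H$, so $|\Gamma|\Theta$ is the intersection number of sections with a Cartier divisor supported outside $H$. The shtuka structure gives a rational map $V_i(\tau^*\mathcal F)\to V_i(\mathcal F)$. Twisting by a large divisor of $X_R$ flat over $R$ and pushing forward along $X$, we view it as a rational section of a vector bundle on $\bar H$. It is regular and nowhere zero on $H$, and its order along a section is $-n_i$. After a normalized blow-up outside $H$, each $n_i$ is therefore given by a Cartier divisor, and we may assume that these divisors are locally totally ordered. On each $\sigma$-orbit, $\Phi$ pairs the $l$-th largest $\delta_i$ with the $l$-th largest $n_i$. Hence $f$ is the intersection number with a real linear combination $D$ of Cartier divisors supported outside $H$.

Every prime divisor of $\bar H$ dominating $\Spec R$ has non-negative multiplicity in $D$. Indeed, its local ring contains $K$. Embed it in a complete discrete valuation ring $R_1$ with algebraically closed residue field. The pullback of $E$ along $K\to R_1$ is a stable family without nodes. By Lemma \ref{derivative} it minimizes the function $f$ formed over $R_1$, and its value is $0$. The value of that function at the model given by $\mathcal F$ is a positive multiple of the multiplicity in question.

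Normalize $v(\pi)=1$. Let $c_0$ be the least ratio of the multiplicities of $D$ and of $\pi$ along the components of the special fiber of $\bar H$. Then $D-c_0\operatorname{div}\pi$ is effective. Since effectivity is defined by finitely many rational inequalities and $\bar H$ is normal, this divisor is a non-negative combination of effective Cartier divisors. So $f\ge c_0$ on $\BB_c$. By flatness there is a section through a general closed point of a component attaining the ratio $c_0$. It misses the support of $D-c_0\operatorname{div}\pi$, so $f=c_0$ on it.

Let $x\in\BB^0$ minimize $f$ on $\BB_c$. Choose $\Lambda$ such that $\Phi_\ka(w(\xi))\le\Lambda|\xi|$ always holds. Suppose that the special fiber of $E_x$ has $h>\Lambda$, and move a short way in the direction $\xi$ of Lemma \ref{HN}. By Lemma \ref{derivative}, $f$ decreases. By Lemma \ref{segment}, the new special fiber is the graded torsor $\gr_1$ of $\xi$, which has the same $h$. So we have stayed in $\BB_c$, a contradiction. Hence $x\in\BB_\Lambda$, whatever $c$ is. Since $\BB$ is the union of the $\BB_c$, the minimum on $\BB_\Lambda$ is a global one.
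\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{open}, $\bSht^\mu$ is algebraic. Part (ii) is Proposition \ref{smooth} for $N=\varnothing$. It implies that $\Sht^\mu$ is dense in $\bSht^\mu$.

We decompose $\bSht^\mu$ according to the Galois orbit of $\partial(E_0)$. These orbits are finite, and there is only one if $G$ is semisimple. By Proposition \ref{bounded} each part is of finite type. By Chow's lemma (see \cite{Ol} for stacks), the valuative criteria need only be checked for discrete valuation rings whose generic point maps to a given dense open substack, and the rings may be extended. For the diagonal one applies this to $Y\times_{\bSht^\mu}Y\to Y\times Y$, where $Y$ is a smooth atlas; the preimage of $\Sht^\mu$ is dense in the source.

By Lemma \ref{derivative} and Proposition \ref{minimum}, a stable shtuka over $K$ has exactly one stable extension after enlarging $K$. So the diagonal is proper and each part is proper over $B$. The stabilizers are affine, hence the diagonal is finite. This proves (i).

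For (iii) let $n=0$. The triangle inequality gives $\pa{\chi_i,w(\xi)}\ge\pa{\chi_i,q\sigma\tp\xi-\tp\xi}$. By \eqref{approx} this proves the first inclusion, without error term if $\sigma$ acts trivially. The second inclusion is Step 2 of the proof of Proposition \ref{estimate} with $J=\varnothing$. If $\sigma$ acts trivially and $e>0$, that step produces a vertex with $\psi\xi=\xi$ and $\eps(\xi)>0$. This contradicts stability, so $e=0$. \qed

\section{Examples}\label{s4}
\subsection{Shtukas with a Level Structure}
Let $N\subset X$ be any finite subscheme, not necessarily reduced, and let $B$ map to $(X\setminus N)^I$. Let $\Sht_N^\mu\to\Sht^\mu$ be the $\GG(\OO_N)$-torsor of level structures along $N$. By Lang's theorem, the open substack of $\mathcal C_N$ without nodes is the classifying stack of $\GG(\OO_N)$. Let $\tilde{\mathcal C}_N$ be the normalization of $\mathcal C_N$ in the universal torsor $\Spec\Fq$. It is finite over $\mathcal C_N$ and has a dense open immersion $j_0\colon\Spec\Fq\to\tilde{\mathcal C}_N$. It depends neither on the legs nor on $Z$. We put
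\[
 \bSht^\mu_N:=\bSht^\mu\times_{\mathcal C_N}\tilde{\mathcal C}_N\,.
\]

\begin{theorem}\label{level}
If $\mu$ is sufficiently deep in terms of $\deg N$, then $\bSht^\mu_N$ is a disjoint union of stacks proper over $B$, and
\[
 \bSht^\mu_N\to\Hk\times\,\tilde{\mathcal C}_N
\]
is smooth. The preimage of $\Hk\times\Spec\Fq$ is $\Sht^\mu_N$, and it is dense.
\end{theorem}
\begin{proof}
This follows from Theorem \ref{main} and Proposition \ref{smooth} by base change.
\end{proof}

\begin{corollary}
Let $\ell\nmid q$, and let $\mathcal S$ be a constructible $\QQ_\ell$-complex on $\Hk$ which is universally locally acyclic over $B$. Let $\mu$ be as in Theorem \ref{level}, and let $p$ be the projection to $B$ of one of the parts of $\Sht_N^\mu$ defined by $\partial$. Then all sheaves $R^ip_!\mathcal S$ are lisse.
\end{corollary}
\begin{proof}
The extension of $\mathcal S$ by zero to $\bSht^\mu_N$ is a smooth pullback of $\mathcal S\boxtimes j_{0!}\QQ_\ell$. Every constructible complex over a field is universally locally acyclic, so this external product is universally locally acyclic over $B$. That property is preserved by smooth pullback and by proper direct image.
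\end{proof}

The corollary applies to the sheaves of the geometric Satake equivalence, over the locus where $\GG$ is reductive. For these, Xue \cite{Xue} proved by a different method that the inductive limit over all truncations is ind-lisse. The corollary gives the statement for each deep truncation separately.

\subsection{$\mathcal D$-Shtukas}
Let $\mathcal D$ be a maximal order in a central division algebra over $F$, and let $\GG=\mathcal D^\times$. The stack of $\mathcal D$-shtukas of fixed degree, with legs away from the ramification, is of finite type but in general not proper \cite{Lau}. By Theorem \ref{main}, (iii), all of it is $\mu$-stable for deep $\mu$. For a sequence of minuscule modifications $Z$ is smooth, and we obtain a smooth compactification with relative normal crossings boundary. It extends to a proper stack over the ramified places, with the singularities of $Z$.

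\subsection{Unitary Shtukas}
Let $X_1\to X$ be an \'etale double cover, $q$ odd, and $\GG$ the associated unitary group scheme in $n$ variables. For $r$ legs with the standard minuscule modifications we have $B=X_1^r$, and $Z$ is an iterated $\mathbb P^{n-1}$-bundle. So the truncated stacks of unitary shtukas have compactifications which are smooth and proper over $X_1^r$, with relative normal crossings boundary.

\subsection{Iwahori Level}
Let $\GG$ be the model of $\GL_n$ with Iwahori level at a place $y$. Consider shtukas with one simple zero and one simple pole, where only the zero may meet $y$. \'Etale locally $Z$ is smooth over $\{z_1\cdots z_n=t\}$, where $t$ is a uniformizer at $y$ evaluated at the zero. Thus each part of $\bSht^\mu$ is a proper semistable model, and its boundary has normal crossings with the fiber over $y$.

\end{document}
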